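\documentclass[letterpaper, reqno, 11pt]{amsart}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{conjecture}{Conjecture}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}

\begin{document}
\title{On Furstenberg sets and exceptional projections in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the $(s,t)$-Furstenberg set problem for $k$-planes in $\R^n$, for all values of $n$, $k$, $s$ and $t$. We also obtain the sharp bound for the dimension of the exceptional set in the Marstrand--Mattila projection theorem, for every Grassmannian. The proof applies the planar Furstenberg estimate infinitesimally to an entropy function of many variables, and integrates the resulting inequalities using a minimum principle and Mann's theorem on sumsets.
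\end{abstract}

\maketitle

\section{Introduction}

Problems of Kakeya type ask how small a set can be if it meets each of many $\delta$-tubes substantially. When the set is semialgebraic and the directions are separated, Katz and Rogers \cite{KR} gave the answer by verifying the polynomial Wolff axioms of Guth and Zahl \cite{GZ}; their loss of $\delta^{-\varepsilon}$ was later removed in \cite{BS}. For arbitrary sets, the work of Wang and Zahl \cite{WZ} in $\R^3$ has been followed by the announcement of the Kakeya maximal inequality in all dimensions \cite{OAI}. Here we consider the fractal form of the question, which goes back to Furstenberg, Wolff \cite{W} and Katz--Tao \cite{KT}. The set is arbitrary, it meets each line only in a fractal, and nothing is known about the family of lines except its dimension. Throughout, $\dim$ denotes Hausdorff dimension.

\begin{conjecture}\label{conj}
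Let $0<s\le 1$ and $t=2l+\tau$, where $0\le l\le n-2$ is an integer and $0<\tau\le2$. If $E\subset\R^n$ meets every member of a $t$-dimensional family of lines in a set of dimension at least $s$, then
$$\dim E\ge s+l+\min\Big\{\tau,\frac{s+\tau}{2},1\Big\}.$$
\end{conjecture}

For $n=2$ this is the Furstenberg set conjecture, proved by Orponen and Shmerkin \cite{OS} for regular families and by Ren and Wang \cite{RW} in general. The case $s=1$ is Oberlin's conjecture on unions of lines, proved by Zahl \cite{Z}. We will prove Conjecture~\ref{conj} in all dimensions, and with lines replaced by planes of any dimension.

\begin{defn}
A set $E\subset\R^n$ is an $(s,t)$-Furstenberg set for $k$-planes if there is a family of affine $k$-planes, of dimension at least $t$, each of which meets $E$ in a set of dimension at least $s$.
\end{defn}

Let $1\le k<n$ and $m=n-k$. Given $0<s\le k$ and $0<t\le m(k+1)$, write $s=d+\sigma$ with $d\in\Z$ and $0<\sigma\le1$. If $t\le m(k-d-1)$, set $\mathbf F(s,t)=s$. Otherwise write
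\begin{equation}\label{tdec}
t=m(k-d-1)+(d+2)l+\tau,\qquad l\in\Z,\quad 0<\tau\le d+2,
\end{equation}
and set $\mathbf F(s,t)=s+l+\min\{\tau,\frac{\sigma+\tau}{2},1\}$. Conjecture~\ref{conj} is the case $k=1$ of the following theorem.

\begin{thm}\label{furst}
Every $(s,t)$-Furstenberg set for $k$-planes in $\R^n$ has dimension at least $\mathbf F(s,t)$. This is sharp for all $n$, $k$, $s$ and $t$.
\end{thm}

The case $s=k$ is due to Gan \cite{Ga2}, and earlier bounds for $s<k$ can be found in \cite{HKM, He1, DOV}. The exponent $\mathbf F$ was identified by Gan \cite{Ga1} over prime fields, where he showed that it would follow from the planar case.

The dual problem concerns the orthogonal projections $\pi_W$ onto the $m$-dimensional subspaces $W\in G(n,m)$. For $u,w>0$, define
$$\phi(u,w)=\lceil u\rceil\lceil w\rceil-\big(\lceil u\rceil+\lceil w\rceil-u-w-1\big)_+.$$

\begin{thm}\label{proj}
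Let $A\subset\R^n$ be a Borel set of dimension $t$, and let $\max\{0,t-k\}\le p<\min\{t,m\}$. Then
$$\dim\big\{W\in G(n,m):\dim\pi_W(A)\le p\big\}\le mk-\phi(m-p,\,t-p).$$
This is sharp for all $n$, $m$, $t$ and $p$.
\end{thm}

The exceptional set is empty when $p<t-k$. The classical bounds of Kaufman \cite{K} and Mattila \cite{Ma}, and of Falconer \cite{F}, have $m-p$ and $t-p$ respectively in place of $\phi$; see also \cite{He2}. The case $n=2$ was settled in \cite{RW}, and the cases $m=1$ and $m=n-1$ by Cholak, Cs\"ornyei, Lutz, Lutz, Mayordomo and Stull \cite{C}. The general exponent again agrees with that of \cite{Ga1}.

Both theorems come from single-scale estimates. Call a nonempty $\delta$-separated set $P$ a $(\delta,s,C)$-set if every ball of radius $r\ge\delta$ contains at most $Cr^s\#P$ of its elements.

\begin{thm}\label{disc}
For every $\varepsilon>0$ there are $\eta,\delta_0>0$, depending also on $n,k,s,t$, so that the following holds for $\delta<\delta_0$. Let $\mathbb V$ be a $(\delta,t,\delta^{-\eta})$-set of $k$-planes in $\R^n$, and for each of them choose a $(\delta,s,\delta^{-\eta})$-set of points of the unit ball lying within $\delta$ of it. Then at least $\delta^{\varepsilon-\mathbf F(s,t)}$ balls of radius $\delta$ are needed to cover these points.
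\end{thm}

For $k=1$, the hypothesis on $\mathbb V$ only limits the number of tubes in a thicker tube. If one imposes the Wolff axioms or separated directions, stronger bounds are expected (see \cite{WW}), and we do not address those here.

Over a prime field one can slice down to the plane and count. In $\R^n$ this is obstructed, as the dimensions of the slices can oscillate with the scale and $\mathbf F$ is not convex. Instead, we record the entropy of a random incident point--plane pair with a different resolution in each coordinate. In the second section we show that this function is differentiable at almost every point of a critical subspace. The planar theorem then gives an inequality for each triple of partial derivatives. This is in the spirit of local entropy averages \cite{HS}, and can be viewed as a quantitative form of the high entropy method of Einsiedler and Katok \cite{EK}.

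In the third section we prove a sumset inequality that deals with the oscillation, by reducing it to Mann's theorem with a finite analogue of the Marstrand--Falconer projection argument. In the fourth we integrate the differential inequalities. Nonconvex inequalities that hold only almost everywhere cannot usually be integrated, but submodularity allows us to use them at a minimum, as one would for a viscosity solution. The final section contains the deduction of the three theorems and the examples.

\section{Flags, entropy and the planar Furstenberg estimate}

A \emph{flag} is a triple $\omega=(\x,\y,V)\in\R^k\times\R^m\times\R^{m\times k}$. Its \emph{point} is $(\x,\y)$. Its \emph{plane} is the graph of $\x'\mapsto\z+V\x'$, where $\z=\y-V\x$, and we identify this with $(\z,V)$. We let $\delta$ tend to zero along a sequence, and for each $\delta$ we consider a probability measure $\mu$ on a finite set of flags in a fixed bounded set. Implicit constants never depend on $\delta$.

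The resolutions are indexed by vectors $\theta=(\alpha_i,\beta_{ij},\gamma_j)$ with real entries, where $1\le i\le m$ and $1\le j\le k$. We order them coordinatewise, and set
$$\Theta=\{\theta:\alpha_i\le\beta_{ij}+\gamma_j\text{ for all }i,j\},\qquad \Theta_0=\{\theta:\alpha_i=\beta_{ij}+\gamma_j\text{ for all }i,j\}.$$
The cone $\Theta$ is closed under coordinatewise maxima, and contains the subspace $\Theta_0$. For $\theta\in\Theta$, two flags are \emph{$\theta$-close} if, for all $i$ and $j$,
$$|x_j'-x_j|\lesssim\delta^{\gamma_j},\qquad |V_{ij}'-V_{ij}|\lesssim\delta^{\beta_{ij}},\qquad \big|\big(\y'-\y-V(\x'-\x)\big)_i\big|\lesssim\delta^{\alpha_i}.$$
Since $\theta\in\Theta$, this relation is symmetric and transitive up to the values of the constants.

We partition the flags into \emph{$\theta$-cells} as follows. Round $x_j$ down to a multiple of $\delta^{\gamma_j}$, round $V_{ij}$ down to a multiple $\bar V_{ij}$ of $\delta^{\beta_{ij}}$, and round $(\y-\bar V\x)_i$ down to a multiple of $\delta^{\alpha_i}$. Flags in one cell are $\theta$-close, and the flags that are $\theta$-close to a given flag meet $O(1)$ cells. Consequently, if $\theta\le\theta'$, then a $\theta'$-cell meets $O(1)$ $\theta$-cells. In the other direction, a $\theta$-cell meets $O(\delta^{-\|\theta'-\theta\|_1})$ $\theta'$-cells. Finally, the intersection of a $\theta$-cell and a $\theta'$-cell meets $O(1)$ cells with parameter $\max\{\theta,\theta'\}$.

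\begin{lem}\label{unif}
After passing to a subsequence and conditioning $\mu$ on a set of measure $\delta^{o(1)}$, there is a Lipschitz function $H$ on $\Theta$ with the following properties. Every $\theta$-cell has measure at most $\delta^{H(\theta)-o(1)}$, and the support of $\mu$ meets at most $\delta^{-H(\theta)-o(1)}$ of them. If $\theta\le\theta'$, then
\begin{equation}\label{lip}
0\le H(\theta')-H(\theta)\le\|\theta'-\theta\|_1.
\end{equation}
If, in addition, $e$ is the unit vector of a coordinate $\beta_{ij}$ or $\gamma_j$ in which $\theta$ and $\theta'$ agree, then
\begin{equation}\label{sub}
H(\theta'+he)-H(\theta')\le H(\theta+he)-H(\theta),\qquad h\ge0.
\end{equation}
\end{lem}

\begin{proof}
Enumerate the rational points of $\Theta$ and consider the first $J$ of them. For each, the flags occupy at most $\delta^{-C_\theta}$ cells, and we discard the cells of measure less than $\delta^{C_\theta+1}$. Sort the remaining flags according to the $J$ numbers $\log_\delta\mu(\text{cell})$, rounded to multiples of $1/J$. The number of classes is bounded in terms of $J$, so if $J\to\infty$ slowly enough, the heaviest class has measure $\delta^{o(1)}$. We condition on this class and take a diagonal subsequence. This gives the two bounds for rational $\theta$.

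The comparisons between cells give \eqref{lip}. As $\Theta$ is closed under maxima, $H$ is Lipschitz and so extends to $\Theta$. Every $\theta$ lies between two nearby rational parameters, so the two bounds extend as well.

Let $Q_\theta$ be the cell of a random flag and let $\mathbf H$ denote Shannon entropy. The two bounds imply that $\mathbf H(Q_\theta)=(H(\theta)+o(1))\log\delta^{-1}$. Up to errors of size $O(1)$, we have
$$\mathbf H(Q_{\theta'+he})-\mathbf H(Q_{\theta'})\le\mathbf H(Q_{\theta+he}\,|\,Q_{\theta'})\le\mathbf H(Q_{\theta+he}\,|\,Q_{\theta})=\mathbf H(Q_{\theta+he})-\mathbf H(Q_\theta),$$
which yields \eqref{sub}.
\end{proof}

Since $\Theta_0$ is a null subset of the boundary of $\Theta$, the following lemma is not a consequence of Rademacher's theorem alone.

\begin{lem}\label{diff}
For almost every $\theta\in\Theta_0$, there are numbers $a_i,b_{ij},c_j\in[0,1]$ so that
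\begin{equation}\label{der}
H(\theta+\xi)=H(\theta)+\sum_ia_i\xi_{\alpha_i}+\sum_{i,j}b_{ij}\xi_{\beta_{ij}}+\sum_jc_j\xi_{\gamma_j}+o(|\xi|),\qquad\xi\in\Theta.
\end{equation}
\end{lem}

\begin{proof}
Fix $i,j$, let $e$ be the unit vector of $\beta_{ij}$, and write $\theta=(\hat\theta,y)$ with $y=\beta_{ij}$. Define $\zeta\in\Theta_0$ by $\alpha_i=\gamma_j=2$, with $\alpha_{i'}=3$ and $\gamma_{j'}=1$ for $i'\neq i$ and $j'\neq j$. Its $\beta_{ij}$ coordinate vanishes and all of its other coordinates are positive.

Call a rational vector $q$ admissible for $y$ if $(q,y)$ is in the interior of $\Theta$. For almost every $y$, the derivative $D_q=\partial_yH(q,y)$ exists for every admissible $q$, and by \eqref{sub} it is nonincreasing in~$q$. If $\theta\in\Theta_0$ and $\rho>0$, there is an admissible $q$ that lies strictly between $\hat\theta$ and $\hat\theta+\rho\hat\zeta$ in every coordinate: take the midpoint, lower its $\alpha$ coordinates slightly, and perturb. Thus the numbers
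$$g^-(\theta)=\inf_{q<\hat\theta}D_q,\qquad g^+(\theta)=\sup_{q>\hat\theta}D_q$$
satisfy $g^-(\theta+\rho\zeta)\le g^+(\theta)\le g^-(\theta)$. Along a line parallel to $\zeta$, the intervals $(g^+,g^-)$ are therefore disjoint, and all but countably many are empty. By Fubini's theorem, $g^+(\theta)=g^-(\theta)$ for almost every $\theta\in\Theta_0$. We denote the common value by $b_{ij}$.

At such a point, choose admissible $q<\hat\theta<q'$ with $D_q$ and $D_{q'}$ as close as we like to $b_{ij}$. For small $\xi\in\Theta$ and $h\ge0$, inequality \eqref{sub} places $H(\theta+\xi+he)-H(\theta+\xi)$ between the corresponding increments of $H(q',\cdot)$ and $H(q,\cdot)$. These functions are differentiable at $y$, and so
\begin{equation}\label{strict}
H(\theta+\xi+he)-H(\theta+\xi)=b_{ij}h+o(|\xi|+h).
\end{equation}
Every $\xi\in\Theta$ is the sum of a vector in $\Theta_0$ and nonnegative multiples of the unit vectors of the $\beta_{ij}$, and this decomposition is linear. Thus \eqref{der} follows from Rademacher's theorem on $\Theta_0$ and $mk$ applications of \eqref{strict}. The coefficients lie in $[0,1]$ by \eqref{lip}.
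\end{proof}

Our only input from geometry is the case $n=2$ of Theorem~\ref{disc}. It appears, after point--line duality, as \cite[Theorem 4.1]{RW}.

\begin{thm}[Orponen--Shmerkin, Ren--Wang]\label{RW}
Given $0<s\le1$, $0<t\le2$ and $\varepsilon>0$, there is $\eta>0$ so that the following holds for small $\rho$. Consider a $(\rho,t,\rho^{-\eta})$-set of lines in $\R^2$, each with a $(\rho,s,\rho^{-\eta})$-set of points of a fixed ball in its $O(\rho)$-neighborhood. Then at least $\rho^{\varepsilon-s-\min\{t,(s+t)/2,1\}}$ balls of radius $\rho$ are needed to cover the points.
\end{thm}

For $u,w\in[0,1]$, we write $u*w=\min\{1,u+w\}$ if both are positive, and $u*w=0$ otherwise.

\begin{lem}\label{rule}
Whenever \eqref{der} holds at $\theta\in\Theta_0$, we have $1-b_{ij}\ge(1-a_i)*c_j$ for all $i$ and $j$.
\end{lem}

\begin{proof}
Fix $i,j$ and write $a,b,c$ for $a_i,b_{ij},c_j$. We may suppose that $b,c>0$, and it suffices to prove that $a\ge\min\{1,b+c\}$.

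For $\lambda\in[0,1]^3$ with $\lambda_1\le\lambda_2+\lambda_3$, let $\theta_\lambda\in\Theta$ be obtained from $\theta$ by adding $h\lambda_1,h\lambda_2,h\lambda_3$ to $\alpha_i,\beta_{ij},\gamma_j$ respectively, and adding $h$ to every other $\gamma_{j'}$. Let $\kappa$ be the reciprocal of a large integer. By \eqref{der}, we can fix $h>0$ so that
\begin{equation}\label{lin}
\big|H(\theta_\lambda)-H(\theta_0)-h(a\lambda_1+b\lambda_2+c\lambda_3)\big|\le\kappa h.
\end{equation}
Set $\rho=\delta^h$, and consider only the finitely many $\lambda\in\kappa\Z^3$, say $J$ of them.

We repeatedly delete any $\theta_\lambda$-cell whose remaining measure is less than $(2JN_\lambda)^{-1}$, where $N_\lambda$ is the number of $\theta_\lambda$-cells that were occupied at the start. A set $\Omega$ of measure at least $1/2$ survives, and each $\theta_\lambda$-cell that meets $\Omega$ does so in measure $\delta^{H(\theta_\lambda)+o(1)}$. Comparing measures, we see that for $\lambda\le\lambda'$, the flags of $\Omega$ that are $\theta_\lambda$-close to a given flag of $\Omega$ meet
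\begin{equation}\label{count}
\delta^{H(\theta_\lambda)-H(\theta_{\lambda'})+o(1)}
\end{equation}
cells with parameter $\theta_{\lambda'}$.

Fix $\omega^0=(\x^0,\y^0,V^0)\in\Omega$. To each flag that is $\theta_0$-close to $\omega^0$, we associate the bounded numbers
$$X=\frac{x_j-x_j^0}{\delta^{\gamma_j}},\qquad S=\frac{V_{ij}-V^0_{ij}}{\delta^{\beta_{ij}}},\qquad Y=\frac{(\y-\y^0-V^0(\x-\x^0))_i}{\delta^{\alpha_i}},$$
and so the planar point $(X,Y)$ and the line through it with slope $S$. Since $\theta\in\Theta_0$ and $|x_{j'}'-x_{j'}|\lesssim\rho\delta^{\gamma_{j'}}$ for $j'\ne j$, two such flags satisfy
$$\delta^{-\alpha_i}\big(\y'-\y-V(\x'-\x)\big)_i=Y'-Y-S(X'-X)+O(\rho).$$
Hence they are $\theta_\lambda$-close exactly when
$$|Y'-Y-S(X'-X)|\lesssim\rho^{\lambda_1},\qquad|S'-S|\lesssim\rho^{\lambda_2},\qquad|X'-X|\lesssim\rho^{\lambda_3}.$$
For $\lambda=(r,r,0)$, this says that the lines are within $O(\rho^r)$ of each other. For $\lambda=(1,0,1)$, it says that the points are within $O(\rho)$. For $\lambda=(1,1,r)$, it says that the lines are within $O(\rho)$ and the points are within $O(\rho^r)$.

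We now apply \eqref{lin} and \eqref{count} to these three choices. A maximal $\rho$-separated set of the lines arising from $\Omega$ is a $(\rho,a+b,\rho^{-O(\kappa)})$-set. Each of these lines has a $(\rho,c,\rho^{-O(\kappa)})$-set of the points in its $O(\rho)$-neighborhood. All of the points are covered by $\rho^{-a-c-O(\kappa)}$ balls of radius $\rho$. Applying Theorem~\ref{RW} and letting $\kappa\to0$, we obtain
$$a\ge\min\Big\{a+b,\frac{a+b+c}{2},1\Big\}.$$
As $b>0$, either $a\ge b+c$ or $a\ge1$.
\end{proof}

\section{Sumsets and Mann's theorem}

We will use the following classical result \cite{M}.

\begin{thm}[Mann]\label{Mann}
Let $A$ and $B$ be sets of nonnegative integers that contain $0$. Suppose that $\#(A\cap[1,y])\ge\alpha y$ and $\#(B\cap[1,y])\ge\beta y$ for $y=1,\dots,N$. Then $\#((A+B)\cap[1,N])\ge\min\{1,\alpha+\beta\}N$.
\end{thm}

We need a version for functions whose level sets are not assumed to be dense individually.

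\begin{lem}\label{discMann}
Let $u$ and $w$ be functions on $\{0,\dots,N-1\}$ with values in $\{0,\dots,m\}$ and $\{0,\dots,k\}$ respectively. Suppose that $u_0,w_0>0$ and
$$\sum_{x<y}u(x)\ge u_0y,\qquad\sum_{x<y}w(x)\ge w_0y,\qquad y=1,\dots,N.$$
Then the sets $U_i=\{u\ge i\}$ and $W_j=\{w\ge j\}$ satisfy
\begin{equation}\label{area}
\sum_{i=1}^m\sum_{j=1}^k\#\big((U_i+W_j+\{0,1\})\cap[0,N)\big)\ge\phi(u_0,w_0)N.
\end{equation}
\end{lem}

\begin{proof}
Write $u_0=P-1+u'$ and $w_0=Q-1+w'$, with $P,Q\in\Z$ and $u',w'\in(0,1]$, so that $\phi(u_0,w_0)=PQ-1+\min\{1,u'+w'\}$. Take a prime $q>2N(N+1)$ and let $R=\mathbb F_q[X]/(X^N)$. All spans and dimensions are over $\mathbb F_q$. Let $\mathcal U\subset R^m$ be spanned by the vectors $X^xe_i$ with $x\in U_i$, and define $\mathcal W\subset R^k$ similarly. The reduction of $\mathcal U$ modulo $X^l$ has dimension at least $\lceil u_0l\rceil$.

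We claim that there is an $R$-linear map $\pi:R^m\to R^P$ such that, for each $y=0,\dots,N$, the image of $\pi(\mathcal U)$ in $R^{P-1}\times R/(X^y)$ has dimension at least $(P-1)N+\lceil u'y\rceil$. Choose $\pi$ uniformly at random. Each linear functional on $R^P$ sends $f$ to the coefficient of $X^{N-1}$ in $g\cdot f$, for a unique $g\in R^P$. We say that it has depth $l\ge1$ if $g=X^{N-l}g_0$, where some coordinate of $g_0$ is a unit. In that case $\pi^Tg_0$ is uniform in $R^m$, and so the composition of the functional with $\pi$ is a uniformly random functional on $(R/(X^l))^m$. This vanishes on $\mathcal U$ with probability at most $q^{-(P-1)l-\lceil u'l\rceil}$.

At most $q^{(P-1)l+\min\{l,y\}}$ functionals of depth $l$ factor through $R^{P-1}\times R/(X^y)$. Both $\lceil u'l\rceil$ and $l-\lceil u'l\rceil$ are nondecreasing in $l$, so the expected number of nonzero functionals that annihilate the image is at most
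$$\sum_{l=1}^Nq^{\min\{l,y\}-\lceil u'l\rceil}\le Nq^{y-\lceil u'y\rceil}.$$
By Markov's inequality, the annihilator has dimension greater than $y-\lceil u'y\rceil$ with probability at most $2N/q$. Summing over $y$ proves the claim.

The leading term of a vector will be the lowest power of $X$ in its first nonzero coordinate. By the case $y=0$ of the claim, every $X^xe_i$ with $i<P$ and $x<N$ is the leading term of a vector in $\pi(\mathcal U)$. By the other cases, the set $A$ of those $x$ for which $X^xe_P$ is a leading term satisfies $\#(A\cap[0,y))\ge u'y$ for $y\le N$. In particular $0\in A$. In the same way we obtain $\pi':R^k\to R^Q$ and a set $B$ for $\mathcal W$.

The left-hand side of \eqref{area} is the dimension of the span of the matrices $f\otimes g$ and $Xf\otimes g$, with $f\in\mathcal U$ and $g\in\mathcal W$. Applying $\pi\otimes\pi'$ does not increase this dimension. Order the entries of a $P\times Q$ matrix lexicographically. If $f$ and $g$ have leading terms $X^xe_i$ and $X^ze_j$ with $x+z<N$, then $f\otimes g$ has leading term $X^{x+z}$ in the entry $(i,j)$. Thus, after projecting, all $N$ powers occur as leading terms in each entry other than $(P,Q)$. In that entry we obtain the powers in $(A+B+\{0,1\})\cap[0,N)$. Applying Theorem~\ref{Mann} to $\{0\}\cup(A+1)$ and $\{0\}\cup(B+1)$ shows that there are at least $\min\{1,u'+w'\}N$ of these. Matrices with distinct leading terms are linearly independent, and \eqref{area} follows.
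\end{proof}

For $u\ge0$, we define its layers by $u^{(i)}=\min\{1,(u-i+1)_+\}$. Then $\phi(u,w)=\sum_{i,j}u^{(i)}*w^{(j)}$, so that $\phi$ is nondecreasing. It is also continuous as its two arguments increase to a limit.

\begin{lem}\label{contMann}
Let $u,w:[0,T]\to[0,\infty)$ and $e_{ij}:[0,T]\to[0,1]$ be measurable, where $i\le m$ and $j\le k$. Suppose that $u_0,w_0>0$ and
$$\int_0^xu\ge u_0x,\qquad\int_0^xw\ge w_0x,\qquad0\le x\le T.$$
Suppose also that, for almost all $x,z\ge0$ with $x+z\le T$, there are $u_1,\dots,u_m,w_1,\dots,w_k\in[0,1]$ with
$$\sum_iu_i\ge u(x),\qquad\sum_jw_j\ge w(z),\qquad e_{ij}(x+z)\ge u_i*w_j.$$
Then $\int_0^T\sum_{i,j}e_{ij}\ge\phi(u_0,w_0)T$.
\end{lem}

\begin{proof}
Note that $u\le m$ and $w\le k$ almost everywhere. First we replace the $u_i$ and $w_j$ by layers. If $v>0$, $r\in(0,1]$ and $\sum_iu_i\ge v$, then
$$\sum_iu_i*r\ge\min\{\lceil v\rceil,v+r\}.$$
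Indeed, at least $\lceil v\rceil$ of the terms are positive. Either all of the positive terms equal one, or some term equals $u_i+r$. Moreover, the numbers $v^{(i)}*r$ are precisely the layers of the right-hand side. Therefore, for any family of such data indexed by $\lambda$,
$$\sum_i\sup_\lambda u_i^\lambda*r^\lambda\ge\sup_\lambda\sum_i(v^\lambda)^{(i)}*r^\lambda=\sum_i\sup_\lambda\,(v^\lambda)^{(i)}*r^\lambda,$$
and this remains true if some $v^\lambda$ or $r^\lambda$ vanish. We apply this to each column and then to each row, with $\lambda=x$. For almost every $y$, it follows that
$$\sum_{i,j}e_{ij}(y)\ge\sum_{i,j}E_{ij}(y),\qquad E_{ij}(y)=\operatorname*{ess\,sup}_{0<x<y}u^{(i)}(x)*w^{(j)}(y-x).$$

It remains to discretize. Rescale so that $T=1$, fix a large integer $K$, and let $I_\xi=[\xi/L,(\xi+1)/L)$, where $L\to\infty$. Let $\bar u(\xi)$ be the largest multiple of $1/K$ such that $u\ge\bar u(\xi)$ outside a fraction $1/K$ of $I_\xi$. Applying the Lebesgue density theorem to the level sets of $u$, we find that
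$$\sum_{\xi<y}\bar u(\xi)\ge(u_0-1/K)y-o(L),$$
uniformly for $y\le L$. Let $y=\xi_0$ minimize $\sum_{\xi<y}(\bar u(\xi)-u_0+2/K)$. Then $\xi_0=o(L)$, and every average of $\bar u$ that starts from $\xi_0$ is at least $u_0-2/K$. Define $\bar w$ and $\zeta_0$ similarly, and set $L'=L-\xi_0-\zeta_0$.

Consider the integer-valued function on $[0,KL')$ whose level sets are
$$U_i=\big\{K\xi+r:\ 0\le\xi<L',\ \ 0\le r<K\bar u^{(i)}(\xi_0+\xi)\big\}.$$
On the $\xi$th block of length $K$, it is nonincreasing with mean $\bar u(\xi_0+\xi)$. Thus it satisfies the hypothesis of Lemma~\ref{discMann} with $u_0-2/K$. Define $W_j$ in the same way.

Add the $\xi$th block of $U_i$, the $\zeta$th block of $W_j$, and $\{0,1\}$. The result can meet the $\chi$th block only if $\xi+\zeta\in\{\chi-1,\chi\}$, and it does so in an initial segment of length at most $K(\bar u^{(i)}(\xi_0+\xi)*\bar w^{(j)}(\zeta_0+\zeta))$. Suppose that $y\in I_{\xi_0+\zeta_0+\chi}$ is further than $2/(KL)$ from the endpoints. In either case, the points $x\in I_{\xi_0+\xi}$ with $y-x\in I_{\zeta_0+\zeta}$ have measure greater than $2/(KL)$. A set of them of positive measure satisfies both $u(x)\ge\bar u(\xi_0+\xi)$ and $w(y-x)\ge\bar w(\zeta_0+\zeta)$. Hence $KE_{ij}(y)$ is at least the number of elements of $U_i+W_j+\{0,1\}$ in the $\chi$th block. By Lemma~\ref{discMann},
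$$\int_0^1\sum_{i,j}e_{ij}\ge\Big(1-\frac4K\Big)\frac{L'}{L}\,\phi\Big(u_0-\frac2K,w_0-\frac2K\Big).$$
We let $L\to\infty$ and then $K\to\infty$.
\end{proof}

\section{Proof of the estimates for random flags}

We begin with the minimum principle. Its hypotheses are symmetric under exchanging $(\beta,b)$ with $(\gamma,c)$.

\begin{lem}\label{min}
Let $f(\beta,\gamma)$ be Lipschitz on $\R^2$, and let $a,b,c\ge0$ be bounded Borel functions with $\partial_\beta f=a+b$ and $\partial_\gamma f=a+c$ almost everywhere. Suppose that $b(\beta,\cdot)$ and $c(\cdot,\gamma)$ are nonincreasing and left-continuous. Let $p,t\in\R$ and $A>0$. Then either
\begin{equation}\label{good}
f(0,A)-\int_0^Ac(A-z,z)\,dz\ge pA+\min_{0\le\beta\le A}\big(f(\beta,0)-t\beta\big),
\end{equation}
or there are $0\le\beta_0<\alpha_0\le A$ and a measurable function $\tilde a$ so that
\begin{equation}\label{ballot}
\int_{\alpha_0-x}^{\alpha_0}\tilde a\le px,\qquad\int_{\beta_0}^{\beta_0+x}b(y,\alpha_0-y)\,dy\ge(t-p)x,\qquad0\le x\le\alpha_0-\beta_0,
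\end{equation}
and $a(\beta,\gamma)\le\tilde a(\beta+\gamma)$ almost everywhere in the triangle $\beta>\beta_0$, $\gamma>0$, $\beta+\gamma<\alpha_0$.
\end{lem}

\begin{proof}
For $0\le\beta\le\alpha\le A$, we define
\begin{equation}\label{G}
G(\alpha,\beta)=f(\beta,\alpha-\beta)-\int_0^{\alpha-\beta}c(\alpha-z,z)\,dz=f(\alpha,0)-\int_\beta^\alpha b(y,\alpha-y)\,dy.
\end{equation}
The two expressions agree for almost every $\alpha$, since $\frac{d}{dz}f(\alpha-z,z)=c-b$. Taking limits from the left, they agree for every $\alpha$. The second shows that $G$ is lower semicontinuous, and that $G(\cdot,\beta)$ is the sum of a Lipschitz function and a nondecreasing function.

Let $(\alpha_0,\beta_0)$ minimize $G(\alpha,\beta)-p\alpha-(t-p)\beta$. If $\alpha_0=\beta_0$, then comparing with $(A,0)$ gives \eqref{good}. Otherwise, set $\tilde a=\partial_\alpha G(\cdot,\beta_0)$. Comparing with $(\alpha_0-x,\beta_0)$ and with $(\alpha_0,\beta_0+x)$ gives the two inequalities of \eqref{ballot}.

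Now take $\beta_0<\beta<\alpha<\alpha'<\alpha_0$. The second expression in \eqref{G} and the monotonicity of $b$ give the first inequality below. The first expression and the monotonicity of $c$ give the second:
\begin{align*}
G(\alpha',\beta_0)-G(\alpha,\beta_0)&\ge G(\alpha',\beta)-G(\alpha,\beta)\\
&\ge f(\beta,\alpha'-\beta)-f(\beta,\alpha-\beta)-\int_{\alpha-\beta}^{\alpha'-\beta}c(\beta,z)\,dz.
\end{align*}
For almost every $\beta$, the final line equals $\int_{\alpha-\beta}^{\alpha'-\beta}a(\beta,z)\,dz$. Differentiating completes the proof.
\end{proof}

We say that a random vector is \emph{$s$-Frostman} if it lies in any given ball of radius $r\ge\delta$ with probability at most $\delta^{-o(1)}r^s$. For conditional distributions, bounds of this kind are understood to be uniform in the value on which we condition.

\begin{thm}\label{main}
Let $s,t>0$, $\nu\ge0$ and $0\le p<m$, and consider random flags as in the second section.

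\emph{(i)} Suppose that the plane $(\z,V)$ has entries in $\delta\Z$ and is $t$-Frostman. Conditionally on the plane, suppose that $\x$ is $s$-Frostman and lies in any given $\delta$-ball with probability at most $\delta^{\nu-o(1)}$. If
$$t-p>mk-\phi(m-p,s),$$
then at least $\delta^{-\nu-p+o(1)}$ balls of radius $\delta$ are needed to cover the points of the flags.

\emph{(ii)} Suppose that the point $(\x,\y)$ has entries in $\delta\Z$ and is $t$-Frostman. Conditionally on the point, suppose that $V$ is $s$-Frostman and lies in any given $\delta$-ball with probability at most $\delta^{\nu-o(1)}$. If $p<t$ and
$$s>mk-\phi(m-p,t-p),$$
then at least $\delta^{-\nu-p+o(1)}$ balls of radius $\delta$ are needed to cover the planes of the flags.
\end{thm}

\begin{proof}
It suffices to prove the bounds along some subsequence of any given subsequence, so we may apply Lemma~\ref{unif}. We write $(\alpha,\beta,\gamma)$ for the parameter with $\alpha_i=\alpha$, $\beta_{ij}=\beta$ and $\gamma_j=\gamma$ for all $i,j$. Flags are $(\beta,\beta,0)$-close when their planes are within $O(\delta^\beta)$, and $(\gamma,0,\gamma)$-close when their points are within $O(\delta^\gamma)$. Thus we must show that $H(1,0,1)\ge\nu+p$ in case (i), and that $H(1,1,0)\ge\nu+p$ in case (ii).

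Let $\eta>0$ be small. By Lemma~\ref{diff} and Fubini's theorem, there is $\theta^0\in\Theta_0$ with $|\theta^0|<\eta$ so that \eqref{der} holds at $\theta^0+(\beta+\gamma,\beta,\gamma)$ for almost every $(\beta,\gamma)\in\R^2$. Set
$$f(\beta,\gamma)=H\big(\theta^0+(\beta+\gamma,\beta,\gamma)\big).$$
We regard $a_i,b_{ij},c_j$ as functions of $(\beta,\gamma)$, and denote their sums by $a,b,c$. Then $\partial_\beta f=a+b$ and $\partial_\gamma f=a+c$ almost everywhere. By \eqref{sub}, each $b_{ij}$ is nonincreasing in $\gamma$ and each $c_j$ is nonincreasing in $\beta$, on the set where \eqref{der} holds. After modifying them on a null set, they are monotone and left-continuous in these variables everywhere. Lemma~\ref{rule} holds almost everywhere.

\smallskip
\emph{Case} (i). The conditioning in Lemma~\ref{unif} preserves the Frostman bound for the plane, so that
\begin{equation}\label{init}
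H(\beta,\beta,0)\ge t\beta,\qquad0\le\beta\le1.
\end{equation}
When every $\alpha_i$ and $\beta_{ij}$ exceeds one, $\theta$-close flags have the same plane. In that region $H$ therefore depends only on the $\gamma_j$. We claim that
\begin{equation}\label{cond}
H(2,2,\gamma)-H(2,2,0)\ge s\gamma\quad(0\le\gamma\le1),\qquad H(2,2,1)-H(2,2,0)\ge\nu.
\end{equation}
Let $\mu'\le\delta^{-o(1)}\mu$ be the conditioned measure. For a plane $\Pi$ and a cube $I\subset\R^k$ of side $\delta^\gamma$, we have $\mu'(\Pi,I)\le\delta^{s\gamma-o(1)}\mu(\Pi)$. Hence the conditional entropy of $I$ given $\Pi$, with respect to $\mu'$, is at least
$$(s\gamma-o(1))\log\delta^{-1}+\sum_\Pi\mu'(\Pi)\log\frac{\mu'(\Pi)}{\mu(\Pi)}.$$
The sum is nonnegative by Jensen's inequality, which proves the first part of \eqref{cond}. The second is proved in the same way.

Choose a typical $\beta_1\in(2,3)$ and set $w(z)=c(\beta_1,z)$. For almost every $z\in[0,1]$, we have $a(\beta_1,z)=0$ and so $w(z)=\partial_\gamma f(\beta_1,z)$. By \eqref{cond}, $\int_0^\gamma w\ge s\gamma-O(\eta)$. Let $s'=s-\sqrt\eta$, and let $\gamma^*$ minimize $\int_0^\gamma(w-s')$ over $[0,1]$. Then $\gamma^*=O(\sqrt\eta)$. We move the origin of the $\gamma$ variable to $\gamma^*$ and put $A=1-\gamma^*$, after which
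\begin{equation}\label{wb}
\int_0^xw\ge s'x\quad(0\le x\le A),\qquad\int_0^Aw\ge\nu-O(\sqrt\eta).
\end{equation}
Note also that $c(\beta,z)\ge w(z)$ whenever $\beta\le1$.

We apply Lemma~\ref{min}, and suppose first that the second alternative holds. With $T=\alpha_0-\beta_0$, define
$$u(x)=\big(m-\tilde a(\alpha_0-x)\big)_+,\qquad e_{ij}(y)=1-b_{ij}(\alpha_0-y,y).$$
By \eqref{ballot}, we have $\int_0^xu\ge(m-p)x$ and $\int_0^T\sum e_{ij}\le(mk-t+p)T$. Given $x,z>0$ with $x+z<T$, consider the point $(\beta,\gamma)=(\alpha_0-x-z,z)$, and let $u_i=1-a_i$ and $w_j=c_j$ there. Almost always, $\sum u_i\ge u(x)$ and $\sum w_j\ge w(z)$. By monotonicity and Lemma~\ref{rule},
$$e_{ij}(x+z)=1-b_{ij}(\beta,x+z)\ge1-b_{ij}(\beta,z)\ge u_i*w_j.$$
Lemma~\ref{contMann} now gives $mk-t+p\ge\phi(m-p,s')$, which contradicts the hypothesis when $\eta$ is small.

Thus \eqref{good} holds. Combining it with \eqref{init} and \eqref{wb}, we obtain
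$$H(1,0,1)+O(\eta)\ge f(0,A)\ge\int_0^Aw+pA-O(\sqrt\eta)\ge\nu+p-O(\sqrt\eta),$$
and we let $\eta\to0$.

\smallskip
\emph{Case} (ii). Now $H(\gamma,0,\gamma)\ge t\gamma$. When every $\alpha_i$ and $\gamma_j$ exceeds one, $\theta$-close flags have the same point, and \eqref{cond} holds with the roles of $\beta$ and $\gamma$ exchanged. As before, we choose a typical $\gamma_1\in(2,3)$ and move the origin of the $\beta$ variable, so that \eqref{wb} holds with $b(\cdot,\gamma_1)$ in place of $w$.

We apply Lemma~\ref{min} with the two variables exchanged. The second alternative would provide $\gamma_0<\alpha_0$ and $\tilde a$. In that case, let $T=\alpha_0-\gamma_0$, define $u$ as before, and set
$$w(z)=c(T-z,\gamma_0+z),\qquad e_{ij}(y)=1-b_{ij}(T-y,\gamma_1).$$
Then $\int_0^xu\ge(m-p)x$ and $\int_0^xw\ge(t-p)x$, while $\int_0^T\sum e_{ij}\le(mk-s')T$. At the point $(\beta,\gamma)=(T-x-z,\gamma_0+z)$, we almost always have
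$$m-a\ge u(x),\qquad c\ge w(z),\qquad e_{ij}(x+z)\ge1-b_{ij}\ge(1-a_i)*c_j.$$
Lemma~\ref{contMann} gives $mk-s'\ge\phi(m-p,t-p)$, which is again a contradiction for small $\eta$. Therefore the first alternative holds, and
$$f(A,0)\ge\int_0^Ab(y,\gamma_1)\,dy+pA-O(\sqrt\eta)\ge\nu+p-O(\sqrt\eta).$$
Letting $\eta\to0$, we conclude that $H(1,1,0)\ge\nu+p$.
\end{proof}

\section{Proof of Theorems \ref{furst}, \ref{proj} and \ref{disc}}

\begin{proof}[Proof of Theorem~\ref{disc}]
If $\mathbf F(s,t)=s$, then a single plane provides enough points. Otherwise, take $0\le p<\mathbf F(s,t)-s$. Writing $p=l'+\alpha$ with $l'\in\Z$ and $0\le\alpha<1$, we have
$$p+mk-\phi(m-p,s)=m(k-d-1)+(d+2)l'+\alpha+(\alpha-\sigma)_+,$$
and comparison with \eqref{tdec} shows that this is less than $t$.

If the theorem failed for some $\varepsilon$, there would be counterexamples with $\delta\to0$ and $\eta\to0$. After permuting the coordinates, a fixed proportion of the planes are graphs with bounded slope. Choose one of these uniformly, and then choose one of its points uniformly. Round the plane to the $\delta$-grid, and move the point by $O(\delta)$ so that it lies on the rounded plane. The resulting random flag satisfies Theorem~\ref{main}(i) with $\nu=s$. Taking $p>\mathbf F(s,t)-s-\varepsilon$ gives a contradiction.
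\end{proof}

The passage to Hausdorff dimension is standard. It uses the fact that a bounded set with Hausdorff content $\mathcal H^s_\infty$ at least $\kappa$ contains a $(\delta,s,C/\kappa)$-set; see \cite[Lemma 3.13]{FO}.

\begin{proof}[Proof of the lower bound in Theorem~\ref{furst}]
Suppose that $\dim E<f<\mathbf F(s,t)$. Choose $s'<s$ and $t'<t$ with $f<\mathbf F(s',t')$. By countable stability and rescaling, we may assume that $E$ lies in the unit ball and that, for some $c>0$, the planes $\Pi$ with $\mathcal H^{s'}_\infty(E\cap\Pi)\ge c$ form a family of $\mathcal H^{t'}_\infty$ content at least $c$.

Cover $E$ by dyadic cubes of side at most $2^{-j_0}$, where $j_0$ is large, so that at most $2^{jf}$ of them have side $2^{-j}$. Let $E_j$ be the union of the latter. Using the subadditivity of content twice, we find $j\ge j_0$ such that the planes with $\mathcal H^{s'}_\infty(E\cap E_j\cap\Pi)\ge cj^{-2}$ form a family of content at least $cj^{-2}$. Extracting discrete subsets, we contradict Theorem~\ref{disc} with $\delta=2^{-j}$.
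\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{proj}]
We work in a chart of the Grassmannian in which $W^\perp$ is the graph of a bounded matrix $V$. Then $\pi_W$ differs from $(\x,\y)\mapsto\y-V\x$ by a linear isomorphism. Suppose that the exceptional set in this chart has content $\mathcal H^s_\infty$ at least $c>0$, for some $s>mk-\phi(m-p,t-p)$. Choose $p<p'<p''<t'<t$, with $p''<m$, so that $s>mk-\phi(m-p'',t'-p'')$. Frostman's lemma provides a compactly supported probability measure $\lambda$ on $A$ with $\lambda(B(x,r))\lesssim r^{t'}$.

Let $j_0$ be large. For each exceptional $V$, there is $j\ge j_0$ such that the preimage of some $2^{jp'}$ or fewer cubes of side $2^{-j}$ has $\lambda$-measure at least $j^{-2}$. One value of $j$ serves a set of $V$ of content at least $cj^{-2}$. With $\delta=2^{-j}$, we extract from it a $(\delta,s,Cj^2)$-set $\mathbb W$. Letting $j_0\to\infty$ along a subsequence, we may suppose that $\#\mathbb W=\delta^{-\nu+o(1)}$.

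Choose a point according to $\lambda$, and independently choose $V\in\mathbb W$ uniformly. Condition on the event that the point lies in the preimage associated with $V$, which has probability at least $j^{-2}$. Discard the points for which fewer than $\frac12j^{-2}\#\mathbb W$ matrices are available, and round the rest to the $\delta$-grid. The resulting random flag satisfies Theorem~\ref{main}(ii) with $t'$ and $p''$. However, its planes are covered by $\delta^{-\nu-p'-o(1)}$ balls of radius $\delta$, which is a contradiction.
\end{proof}

It remains to see that the bounds are sharp. As in \cite{Ga1}, we take products of planar examples with subspaces. Split the coordinates as
$$\x=(x_1,\x',\x'')\in\R\times\R^d\times\R^{k-d-1},\qquad\y=(y_1,\y',\y'')\in\R\times\R^l\times\R^{m-l-1},$$
and for $E_0\subset\R^2$ define
$$\widetilde E_0=\big\{(\x,\y):(x_1,y_1)\in E_0,\ \x''=0,\ \y''=0\big\},$$
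which has dimension $\dim E_0+d+l$.

For Theorem~\ref{furst}, let $d,\sigma,l,\tau$ be as in \eqref{tdec}. If $\tau\le2$, let $E_0$ be a planar $(\sigma,\tau)$-Furstenberg set of dimension $\sigma+\min\{\tau,\frac{\sigma+\tau}2,1\}$; see \cite{W, RW}. Consider the planes on whose section $\x''=0$ we have $\y''=0$, and $(x_1,y_1)$ lies on a line of the planar family. The dependence of $\y'$ on $(x_1,\x')$, and that of $\y$ on $\x''$, are arbitrary. These planes form a family of dimension at least $\tau+l(d+2)+m(k-d-1)=t$, and each meets $\widetilde E_0$ in dimension at least $s$.

If $\tau>2$, take $E_0=C\times\R$ with $\dim C=\sigma$, and allow $y_1$ to depend arbitrarily on $(x_1,\x')$ as well. If $t\le m(k-d-1)$, use the set where $x_1\in C$, $\x''=0$ and $\y=0$, together with the planes that contain it.

For Theorem~\ref{proj}, write $p=l+\alpha$ and $t-p=d+\sigma$, with $l,d\in\Z$, $0\le\alpha<1$ and $0<\sigma\le1$. There is a Borel set $E_0\subset\R^2$ of dimension $\alpha+\sigma$ whose image under $(x_1,y_1)\mapsto y_1-vx_1$ has dimension at most $\alpha$ for a nonempty set of $v$ of dimension $(\alpha-\sigma)_+$; see \cite{KM, RW}. Take $A=\widetilde E_0$. In the block of $V$ with rows $(y_1,\y'')$ and columns $(x_1,\x')$, let $V_{11}$ be such a $v$ and let the other entries vanish. The remaining entries of $V$ are arbitrary. Then $\y-V\x$ maps $A$ to a set of dimension at most $p$, and these matrices form a set of dimension
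$$mk-(m-l)(d+1)+(\alpha-\sigma)_+=mk-\phi(m-p,t-p).$$

\end{document}
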